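\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fh}{\mathfrak{h}}
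\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\Span}[1]{\langle #1\rangle}

\begin{document}
\title{Growth in automorphism groups of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $G$ be a finitely generated group of automorphisms of an
  irreducible complex variety of dimension $n$. We show that a finite
  symmetric set $A\subseteq G$ with $|A^3|\le K|A|$ is covered by
  $CK^{27n}$ cosets of a nilpotent subgroup, where $C$ depends only on
  $G$. Thus the Helfgott--Lindenstrauss conjecture holds with
  polynomial bounds in these groups, which need not be linear. If
  $\Span A$ has no non-trivial abelian normal subgroup then
  $|A^3|\gg|A|^{1+\varepsilon}$ with $\varepsilon=1/(26n^2)$.

  As a consequence we obtain a product theorem for the subgroups of
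  $\Out(F_r)$. We also give a partial extension to groups of
  birational transformations.
\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite subset of a group. We call $A$ \emph{symmetric} if
$1\in A=A^{-1}$, and we write $A^k$ for the set of products of $k$ of
its elements. The ratio $|A^3|/|A|$ is the \emph{tripling} of $A$.
Finite subgroups have tripling $1$, and the balls in a finitely
generated nilpotent group have bounded tripling.

Helfgott and Lindenstrauss conjectured that all sets of bounded
tripling are built from these two examples. This was confirmed by
Breuillard, Green and Tao \cite{BGT2}: a symmetric set of tripling at
most $K$ is covered by $O_K(1)$ cosets of a finite-by-nilpotent
subgroup. Their proof gives no explicit bound. A quasi-polynomial one
has just been obtained in \cite{QS}, and announced independently by
Jing and Tran \cite{JT}.

A quasi-polynomial bound says nothing when $K$ is a small power of
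$|A|$, and this is the range needed for estimates of the form
$|A^3|\ge|A|^{1+\varepsilon}$. Helfgott's version of the conjecture
asked for polynomial bounds, at least in bounded rank (see \cite{He}).
Examples of Breuillard and Tointon \cite{BT} and of Eberhard \cite{Eb}
show that no single polynomial serves for all groups. This leaves the
following.

\begin{prob}\label{problem}
  For which groups $G$ are there constants $C$ and $c$ such that every
  symmetric subset of $G$ of tripling at most $K$ is covered by $CK^c$
  cosets of a finite-by-nilpotent subgroup?
\end{prob}

Linear groups have this property. The key result is the product
theorem for finite simple groups of Lie type, due to Pyber and Szab\'o
\cite{PS} and to Breuillard, Green and Tao \cite{BGT1}. In
characteristic $0$ the outcome is the following \cite{BGT1}.

\begin{thm}[Breuillard, Green, Tao]\label{linear}
  A symmetric subset of $GL(n,\BC)$ of tripling at most $K$ is covered
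  by $CK^c$ cosets of a nilpotent subgroup, where $C$ and $c$ depend
  only on $n$.
\end{thm}

Arbitrary fields were dealt with by Eberhard, Murphy, Pyber and
Szab\'o \cite{EMPS}, following Gill and Helfgott \cite{GH}. There are
also strong growth estimates which come from negative curvature, for
instance in hyperbolic groups \cite{DS} and mapping class groups
\cite{Ke}.

In this paper we replace linear maps by arbitrary automorphisms of an
algebraic variety $X$. The group $\Aut(X)$ is often infinite
dimensional, and the degrees of the elements of a finitely generated
subgroup are usually unbounded. We settle Problem~\ref{problem} for
all such subgroups in characteristic $0$.

\begin{thm}\label{main}
  Let $X$ be an irreducible complex variety of dimension $n$ and $G$ a
  finitely generated subgroup of $\Aut(X)$. There is a constant
  $C=C(G)$ such that every symmetric set $A\subseteq G$ with
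  $|A^3|\le K|A|$ is covered by at most
  $$
  CK^{27n}
  $$
  cosets of a nilpotent subgroup of $G$.
\end{thm}

The variety is not assumed to be affine, projective or smooth, and no
restriction is placed on degrees. The group $G$ is virtually
residually nilpotent by a theorem of Bass and Lubotzky \cite{BL}, so
Tointon's theorem \cite{To} applies to it and gives a bound
$\exp(K^{O(1)})$. As far as we know, the best bound available before
Theorem~\ref{main} was the quasi-polynomial one valid in all groups.

The results of \cite{PS} produce subgroups which are normal in
$\Span A$, and it is normality that forces generating sets to grow. We
prove the corresponding statements as well.

\begin{thm}\label{normal}
  Let $X$, $G$ and $A$ be as in Theorem~\ref{main}. There are
  constants $C$ and $c$, depending only on $G$, for which the
  following hold.
  \begin{enumerate}[(a)]
  \item If $\Span A$ has no non-trivial abelian normal subgroup then
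    $$
    |A^3|\ge C^{-1}|A|^{1+1/(26n^2)} \;.
    $$
  \item If all nilpotent subgroups of $\Span A$ are virtually abelian
    then $A$ is covered by $CK^{26n^2}$ cosets of an abelian normal
    subgroup of $\Span A$.
  \item In general $A$ is covered by $CK^c$ cosets of a soluble normal
    subgroup of $\Span A$.
  \end{enumerate}
\end{thm}

For $r\ge4$ the outer automorphism group $\Out(F_r)$ of the free group
is not linear \cite{FP}. It does act faithfully on a character
variety, and we obtain a product theorem for all of its subgroups.

\begin{cor}\label{out}
  Let $r\ge3$ and let $A\subseteq\Out(F_r)$ be a symmetric set with
  $|A^3|\le K|A|$. Then $A$ is covered by $C(r)K^{234r^2}$ cosets of
  an abelian normal subgroup of $\Span A$. In particular, if $\Span A$
  has no non-trivial abelian normal subgroup then
  $$
  |A^3|\gg|A|^{1+1/(234r^2)}
  $$
  where the implied constant depends only on $r$.
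\end{cor}

Both theorems are proved in a more general form, see
Theorem~\ref{general}. They apply to the full group of polynomial
automorphisms of affine $n$-space over $\BZ$, to the automorphism
group of any finitely generated complex linear group, and to groups of
formal diffeomorphisms tangent to the identity.

Theorem~\ref{main} yields a version of Gromov's theorem which needs
information at one scale only and allows polynomially large tripling.

\begin{cor}\label{gromov}
  Let $G$, $n$ and $C$ be as in Theorem~\ref{main}, and let
  $S\subseteq G$ be symmetric. If $|S^{3L}|\le(L/C)^{1/(27n)}|S^L|$
  for some integer $L\ge1$, then $\Span S$ is virtually nilpotent.
\end{cor}

For birational transformations, and so for Cremona groups in every
dimension, we have the following partial extension.

\begin{thm}\label{birational}
  Let $X$ be an irreducible complex variety of dimension $n$ and
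  $S\subseteq\Bir(X)$ a finite symmetric set. There is a constant
  $C=C(S)$ such that for all $L\ge1$ every symmetric set
  $A\subseteq S^L$ with $|A^3|\le K|A|$ is covered by
  $$
  CL^{n(n+2)}K^{27n+1}
  $$
  cosets of a nilpotent subgroup.
\end{thm}

The factor involving $L$ is harmless for sets whose size is
superpolynomial in $L$, but we do not know how to remove it. Nor do we
know whether the constant $C$ of Theorem~\ref{main} can be chosen to
depend on $X$ alone, as it can in Theorem~\ref{linear}. Already for
$K=1$ and $X=\BA^n$ that would be a theorem of Jordan type, whose
known proof rests on the boundedness of Fano varieties \cite{PrS},
\cite{Bi}. Our arguments do not apply in positive characteristic.

\subsection{Methods}

We follow the strategy of Pyber and Szab\'o \cite{PS}, which has three
parts. A set that does not grow meets a suitable conjugacy class in
few elements, hence it meets the corresponding centraliser in many.
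One can pass to smaller connected centralisers only boundedly often,
because their dimension drops. Finally, a large centraliser is
compared with its conjugates by the generators, in order to obtain a
conclusion which is invariant under the whole group.

In \cite{PS} the first two parts rest on the finite dimension of the
ambient algebraic group. We have no such group, so both need a
substitute. Let us describe them in the simplest case, when $G$
consists of polynomial automorphisms of $\BZ^n$ which are congruent to
the identity modulo $3$.

Take an element $g\ne1$ of $A^2$ which is $3$-adically closest to the
identity. Its commutators with the elements of $A^2$ are closer still,
and small tripling shows that there are at most $K^9$ of them. So the
centraliser of $g$ is large. This device comes from the proofs of
Jordan's theorem by Bieberbach and Frobenius. It has been used for
approximate groups in \cite{BG}, \cite{BGT2} and \cite{To}.

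One would now like to factor out the centre of this centraliser and
repeat. Each repetition costs a power of $K$, and the nilpotent
subgroup we are looking for can have arbitrarily large class, even for
$n=2$ (see Example~\ref{class}). We therefore factor out as much of
the upper central series as $A^2$ can see, all at once. Our main task
is to show that this is needed at most $3n$ times.

The elements of $G$ have logarithms, which are $3$-adic analytic
vector fields. Vector fields form an infinite dimensional space over
the constants, but a space of dimension $n$ over the field $F$ of
meromorphic functions. With a Lie algebra $\fh$ of vector fields we
associate the set $U(\fh)$ of those vector fields on which $\fh$ acts
nilpotently. Each step of our descent enlarges $U(\fh)$. In
Proposition~\ref{hyperchain} we show that whenever this happens, one
of three monotone dimensions over $F$ has to change. These dimensions
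take over the role played in \cite{PS} by the dimension of a
centraliser.

The $p$-adic approach to automorphism groups is due to Bass and
Lubotzky \cite{BL}, Bell \cite{Be}, Poonen \cite{Po}, and Cantat and
Xie \cite{CX}. Abboud \cite{Ab} has used it to study nilpotent
subgroups. Dimension over a field of functions is a familiar tool for
bounding the derived length of Lie algebras of vector fields, going
back at least to Epstein and Thurston \cite{ET}. We have not seen
Proposition~\ref{hyperchain} elsewhere.

\section{Notation}

From now on $A$ is a finite symmetric subset of a group, $K$ is a real
number with $|A^3|\le K|A|$, and $\Gamma=\Span A$. The letter $n$
denotes a positive integer. For a set $B$ and a subgroup $H$ we write
$[B:H]$ for the number of left cosets of $H$ which meet $B$. The
centre of $H$ is $Z(H)$, and $C_H(g)$ is the centraliser of $g$ in
$H$. The \emph{length} of a chain is its number of strict inclusions.
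If $\Sigma$ is a subset of a vector space over $F$ then $F\Sigma$ is
its span.

\section{Growth in subgroups}

We need Ruzsa's inequality
\begin{equation}\label{ruzsa}
  |A^k|\le K^{k-2}|A|\qquad(k\ge3)
\end{equation}
and some standard consequences of it (see \cite{He} or
\cite[Section~4]{EMPS}).

\begin{lem}\label{count}
  Let $H$ and $H'$ be subgroups and $B$ a finite set.
  \begin{enumerate}[(a)]
  \item $|A^k\cap H|\le K^{k-1}|A^2\cap H|$ for all $k\ge2$.
  \item $[A:H]\le K|A|/|A^2\cap H|$.
  \item If $H'\le H$ then $[A:H']\le[A:H]\,[A^2\cap H:H']$.
  \item $[B:H\cap H']\le[B:H]\,[B:H']$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Multiplying $A^k\cap H$ by representatives of the cosets which meet
  $A$ gives $[A:H]\,|A^k\cap H|\le|A^{k+1}|$. This proves (b). For
  $a\in A$ we have $A\cap aH\subseteq a(A^2\cap H)$. This proves (c)
  and shows that $|A|\le[A:H]\,|A^2\cap H|$. Now (a) follows from
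  \eqref{ruzsa}. Part (d) is clear.
\end{proof}

\section{Dimension and chains of centralisers}
\label{sec:chains}

In this section $F$ is a field, and $W$ is an $n$-dimensional
$F$-vector space of derivations of $F$ which is closed under the
bracket. Recall that
\begin{equation}\label{leibniz}
  [\eta,a\xi]=\eta(a)\xi+a[\eta,\xi]\qquad(a\in F,\ \eta,\xi\in W)\;.
\end{equation}
A \emph{subalgebra} is an additive subgroup of $W$ closed under the
bracket. It is not assumed to be an $F$-subspace.

We begin with ordinary centralisers, taken modulo a subspace.

\begin{prop}\label{centchain}
  Let $E$ be an $F$-subspace of $W$. For $\Sigma\subseteq W$ set
  $$
  \fc_E(\Sigma)=
  \big\{\eta\in W\;\big|\;[\eta,E]\subseteq E,\ [\eta,\Sigma]\subseteq E\big\}\;.
  $$
  For fixed $E$, every chain of sets of this form has length at most
  $2n$.
\end{prop}

\begin{proof}
  Replacing the sets $\Sigma$ by their successive unions, we may
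  assume that they increase along a decreasing chain. Then
  $\dim_F(E+F\Sigma)$ and $\dim_FF\fc_E(\Sigma)$ are monotone and lie
  between $0$ and $n$. Suppose that $\Sigma\subseteq\Sigma'$ give the
  same two dimensions. It is enough to show that
  $\fc_E(\Sigma)=\fc_E(\Sigma')$.

  Choose $\xi_i\in\Sigma$ forming a basis of $E+F\Sigma'$ modulo $E$.
  Let $\xi\in\Sigma'$ and write $\xi\equiv\sum a_i\xi_i$ modulo $E$.
  By \eqref{leibniz}, for $\eta\in\fc_E(\Sigma)$ we have
  $$
  [\eta,\xi]\equiv\sum\eta(a_i)\xi_i\pmod E\;.
  $$
  Hence the elements of $\fc_E(\Sigma')$ kill every $a_i$. So does
  their $F$-span, which contains $\fc_E(\Sigma)$. Therefore
  $[\fc_E(\Sigma),\xi]\subseteq E$, as required.
\end{proof}

A subalgebra $\fh$ acts on $F$ by derivations and on $W$ by the
bracket. If $V\le W$ is an $\fh$-stable $F$-subspace then by
\eqref{leibniz} $\fh$ also acts on the exterior powers of $V$ over
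$F$.

\begin{defn}
  An element $v$ of one of these modules is \emph{$\fh$-unipotent} if
  there is an $N$ such that $\eta_1\eta_2\cdots\eta_Nv=0$ for all
  $\eta_1,\dots,\eta_N\in\fh$. The least such $N$ is the \emph{order}
  of $v$. We denote by $R(\fh)$ and $U(\fh)$ the sets of
  $\fh$-unipotent elements of $F$ and of $W$ respectively.
\end{defn}

By the Leibniz rule, products and wedge products of unipotent elements
are unipotent, of order at most the sum of the orders. In particular
$R(\fh)$ is a ring and $U(\fh)$ is an $R(\fh)$-module. Both are
$\fh$-stable, and both can only increase when $\fh$ decreases.

\begin{rem}\label{fixed}
  A non-zero $\fh$-stable additive group of $\fh$-unipotent elements
  contains a non-zero element killed by $\fh$. Indeed, any non-zero
  element of minimal order will do.
\end{rem}

For $a\in F$ let $da$ denote the $F$-linear form $\eta\mapsto\eta(a)$
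on $W$. Our three dimensions are
$$
r(\fh)=\dim_FF\fh\;,\quad
s(\fh)=\dim_FF\{da\mid a\in R(\fh)\}\;,\quad
u(\fh)=\dim_FFU(\fh)\;.
$$

\begin{lem}\label{functions}
  Let $\fh'\subseteq\fh$ be subalgebras with $r(\fh')=r(\fh)$ and
  $s(\fh')=s(\fh)$. Then $R(\fh')=R(\fh)$.
\end{lem}

\begin{proof}
  Write $R=R(\fh)$ and $V=F\fh=F\fh'$. Suppose that the lemma fails,
  and choose $a\in R(\fh')\setminus R$ whose order with respect to
  $\fh'$ is minimal. Then
  \begin{equation}\label{minimal}
    \eta(a)\in R\quad\text{for all }\eta\in\fh'\;.
  \end{equation}
  Let $t$ be the dimension of the span of the restrictions $db|_V$,
  $b\in R$. Since $s(\fh')=s(\fh)$, this span contains $da|_V$.

  Let $J\subseteq R$ be the additive group generated by the
  determinants
  $$
  \delta=\det\big(\eta_i(b_j)\big)_{1\le i,j\le t}\;,\qquad
  \eta_i\in\fh'\;,\ b_j\in R
  $$
  (the empty determinant is $1$). As $\fh'$ spans $V$, we have
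  $J\ne0$. For $\eta\in\fh'$ the identity
  $$
  \eta\big(\eta_i(b_j)\big)=[\eta,\eta_i](b_j)+\eta_i\big(\eta(b_j)\big)
  $$
  expresses $\eta(\delta)$ as a sum of $2t$ determinants of the same
  kind, in which either one $\eta_i$ is replaced by $[\eta,\eta_i]$ or
  one $b_j$ is replaced by $\eta(b_j)$. So $J$ is $\fh'$-stable. By
  Remark~\ref{fixed} it contains an element $\Delta\ne0$ killed by
  $\fh'$. Then $\Delta$ is killed by $V$, hence $\Delta^{-1}\in R$.

  Consider one of the determinants $\delta$, and let $\eta$ now be an
  arbitrary element of $\fh$. The forms $da,db_1,\dots,db_t$ are
  linearly dependent on $V$, so the matrix of their values at
  $\eta,\eta_1,\dots,\eta_t$ is singular. Expanding its determinant
  along the row of $\eta$ we get
  $$
  \delta\cdot\eta(a)=\sum_{j=1}^tc_j\,\eta(b_j)\;.
  $$
  Up to sign the $c_j$ are minors with entries $\eta_i(a)$ and
  $\eta_i(b_l)$. They do not depend on $\eta$, and they belong to $R$
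  by \eqref{minimal}.

  We write $\Delta$ as an integer combination of determinants
  $\delta$, take the same combination of these identities, and divide
  by $\Delta$. This gives finitely many elements $c'_j,b'_j\in R$ such
  that
  $$
  \eta(a)=\sum_jc'_j\,\eta(b'_j)\quad\text{for all }\eta\in\fh\;.
  $$
  The right hand side is $\fh$-unipotent, and its order is bounded
  independently of $\eta$. Therefore $a\in R$, a contradiction.
\end{proof}

\begin{lem}\label{fields}
  Let $\fh'\subseteq\fh$ be subalgebras with $R(\fh')=R(\fh)$ and
  $u(\fh')=u(\fh)$. Then $U(\fh')=U(\fh)$.
\end{lem}

\begin{proof}
  The space $V=FU(\fh)=FU(\fh')$ is $\fh$-stable, and we may assume
  that its dimension $u$ is positive. In the line $\bigwedge^uV$
  consider the additive group generated by the products
  $\zeta_1\wedge\dots\wedge\zeta_u$ with $\zeta_i\in U(\fh)$. By
  Remark~\ref{fixed} it contains an element $\omega\ne0$ killed by
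  $\fh$.

  Let $\xi\in U(\fh')$. Given $\zeta_1,\dots,\zeta_u\in U(\fh)$,
  define $c,c_i\in F$ by
  $$
  \zeta_1\wedge\dots\wedge\zeta_u=c\,\omega\;,\qquad
  \zeta_1\wedge\dots\wedge\zeta_{i-1}\wedge\xi\wedge
  \zeta_{i+1}\wedge\dots\wedge\zeta_u=c_i\,\omega\;.
  $$
  The elements $c_i\omega$ are $\fh'$-unipotent and $\fh'$ kills
  $\omega$, so $c_i\in R(\fh')=R(\fh)$. Cramer's identity, which is
  valid also when $c=0$, gives
  $$
  c\,\xi=\sum_ic_i\zeta_i\in U(\fh)\;.
  $$
  By the choice of $\omega$ some integer combination of the
  coefficients $c$ arising in this way equals $1$. Hence
  $\xi\in U(\fh)$.
\end{proof}

\begin{prop}\label{hyperchain}
  Let $\fh_0\supseteq\fh_1\supseteq\dots\supseteq\fh_l$ be subalgebras
  of $W$ such that
  $U(\fh_0)\subsetneq U(\fh_1)\subsetneq\dots\subsetneq U(\fh_l)$.
  Then $l\le3n$.
\end{prop}

\begin{proof}
  Each of $r$, $s$ and $u$ is monotone along the chain and takes
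  values between $0$ and $n$. By Lemmas~\ref{functions} and
  \ref{fields} at least one of them changes at every step.
\end{proof}

\section{Automorphisms of the polydisc}

Let $\Bbbk$ be a complete discretely valued field with valuation ring
$O$ and uniformiser $\pi$, of one of the following two kinds. Either
$\Bbbk$ is a finite unramified extension of $\BQ_p$ for an odd prime
$p$ and $\pi=p$, or $\Bbbk=\Bbbk_0((\pi))$ for a field $\Bbbk_0$ of
characteristic $0$. All norms below are ultrametric. In any Banach
algebra over $\Bbbk$ the series $\log$ and $\exp$ are mutually inverse
bijections between the balls $\|g-1\|\le|\pi|$ and $\|\xi\|\le|\pi|$.

Let $T=\Bbbk\langle y_1,\dots,y_n\rangle$ be the Tate algebra, that
is, the domain of power series whose coefficients tend to $0$, normed
by the largest coefficient. Its bounded $\Bbbk$-linear derivations
form the Banach Lie algebra $\ft=\bigoplus_iT\,\partial/\partial y_i$.
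We apply Section~\ref{sec:chains} to the fraction field $F$ of $T$ and
to $W=\bigoplus_iF\,\partial/\partial y_i$. Closed subalgebras of
$\ft$ are understood to be $\Bbbk$-subspaces.

\begin{defn}
  We denote by $\CD_n$ the group of $\Bbbk$-algebra automorphisms $g$
  of $T$ with $\|g-1\|\le|\pi|$ in the operator norm. It acts on $\ft$
  and on $W$ by $\Ad(g)\xi=g\xi g^{-1}$.
\end{defn}

The following is standard (compare \cite{Po}, \cite{CX}).

\begin{fact}\label{log}
  Let $g,h\in\CD_n$.
  \begin{enumerate}[(a)]
  \item We have $\log g\in\ft$, $\log(g^m)=m\log g$ and
    $\Ad(h)\log g=\log(hgh^{-1})$. The elements $g$ and $h$ commute if
    and only if $[\log g,\log h]=0$.
  \item A closed subspace of $\ft$ is stable under $\Ad g$ if and only
    if it is stable under $\ad\log g$.
  \item Let $V$ be the quotient of two closed subspaces of $\ft$ which
    are stable under $\Ad g$ and $\Ad h$. On $V$ we have
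    $\|\Ad g-1\|<1$, and $\Ad g=1$ if and only if $\ad\log g=0$.
    Moreover $\Ad g$ and $\Ad h$ commute on $V$ if and only if
    $\ad[\log g,\log h]$ vanishes on $V$.
  \item If $S\le\CD_n$ and $\log S$ lies in a soluble closed
    subalgebra of $\ft$, then $S$ is soluble.
  \end{enumerate}
\end{fact}

\begin{proof}
  Put $\xi=\log g$. For $a,b\in T$ the expression
  $e^{m\xi}(ab)-e^{m\xi}(a)\,e^{m\xi}(b)$ is a power series in $m$
  which converges on $O$ and vanishes on $\BZ$. By Strassmann's
  theorem it is zero, and its linear term shows that $\xi$ is a
  derivation. The rest of (a) holds because $g$ and $\xi$ are power
  series in each other. We have $\Ad g=\exp(\ad\xi)$ and
  $\|\ad\xi\|\le|\pi|$, so $\Ad g$ and $\ad\xi$ are also power series
  in each other. This gives (b) and (c).

  Let $\fs$ be a closed subalgebra containing $\log S$. By the
  Hausdorff formula \cite[Chapter~II, \S8]{Bo}, $\log$ induces a
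  homomorphism from $S$ to the additive group
  $\fs/\overline{[\fs,\fs]}$. So
  $\log[S,S]\subseteq\overline{[\fs,\fs]}$, and (d) follows by
  induction on the derived length.
\end{proof}

Subgroups of $\CD_n$ are obtained by rescaling.

\begin{lem}\label{rescale}
  Let $\fm$ be the maximal ideal of $O[[x_1,\dots,x_n]]$. The group of
  $O$-automorphisms of this ring which are trivial modulo $\fm^2$
  embeds in $\CD_n$.
\end{lem}

\begin{proof}
  Substituting $x_i=\pi y_i$ defines a continuous injective
  homomorphism $\iota:O[[x_1,\dots,x_n]]\to T$. Its image spans a
  dense subspace, and it maps $\fm^2$ to elements of norm at most
  $|\pi|^2$. If $g$ is trivial modulo $\fm^2$ then
  $\iota(g(x_i))/\pi=y_i+\pi\psi_i$ with $\|\psi_i\|\le1$. The
  substitution $y_i\mapsto y_i+\pi\psi_i$ is an endomorphism
  $\tilde g$ of $T$ with $\|\tilde g-1\|\le|\pi|$, hence it is
  invertible. It is characterised by $\tilde g\iota=\iota g$, so
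  $g\mapsto\tilde g$ is an injective homomorphism.
\end{proof}

\section{Centralisers}

The next lemma is our counterpart of the Centraliser Lemma of
\cite{PS}.

\begin{lem}[Large centraliser]\label{deep}
  Let $H$ be a subgroup and $\rho$ a representation of $H$ on a Banach
  space over $\Bbbk$ such that $\|\rho(h)-1\|<1$ for all $h\in H$.
  Suppose that $A^2\cap H\not\subseteq\ker\rho$. Then there is an
  element $g\in A^2\cap H$ with $\rho(g)\ne1$ for which the subgroup
  $$
  H'=\big\{h\in H\;\big|\;\rho(h)\rho(g)=\rho(g)\rho(h)\big\}
  $$
  satisfies
  \begin{equation}\label{large}
    [A^k\cap H:H']\le K^{2k+5}\quad\text{for all }k\ge2\;.
  \end{equation}
\end{lem}

\begin{proof}
  Choose $g\in A^2\cap H$ so that $\theta=\|\rho(g)-1\|$ is positive
  and as small as possible. The operators $\rho(h)$ are isometries,
  hence
  $$
  P=\big\{h\in H\;\big|\;\|\rho(h)-1\|<\theta\big\}
  $$
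  is a subgroup. By the choice of $g$ we have
  $A^2\cap P\subseteq\ker\rho$.

  For $b\in A^k\cap H$ we have
  $$
  \|\rho(bgb^{-1}g^{-1})-1\|=\|\rho(b)\rho(g)-\rho(g)\rho(b)\|
  \le\|\rho(b)-1\|\cdot\theta<\theta\;,
  $$
  so $bgb^{-1}g^{-1}\in A^{2k+4}\cap P$. The image of this commutator
  under $\rho$ determines the coset $bH'$. Thus
  $[A^k\cap H:H']\le|\rho(A^{2k+4}\cap P)|$.

  Elements of $A^{2k+4}\cap P$ with different images give disjoint
  translates of $A^2\cap P$. Using Lemma~\ref{count}(a) we obtain
  $$
  |\rho(A^{2k+4}\cap P)|\cdot|A^2\cap P|\le|A^{2k+6}\cap P|
  \le K^{2k+5}|A^2\cap P|\;,
  $$
  which proves \eqref{large}.
\end{proof}

To make a large centraliser normal we intersect it with conjugates.
Since $A$ generates $\Gamma$, short conjugating elements suffice.

\begin{lem}[Large core]\label{core}
  Let $H$ be a normal subgroup of $\Gamma$ and $H'$ a proper subgroup
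  of $H$ satisfying \eqref{large}. Suppose that every chain consisting
  of $H$ and intersections of $\Gamma$-conjugates of $H'$ has length
  at most $2n$. Then there is such a chain
  $H\gneq D_1\gneq\dots\gneq D_l$ with $l\ge1$ for which $D_l$ is
  normal in $\Gamma$ and
  $$
  [A:D_l]\le K^{13nl}\,[A:H]\;.
  $$
\end{lem}

\begin{proof}
  We choose elements $w_i\in A^{i-1}$, starting with $w_1=1$, and set
  $D_i=\bigcap_{j\le i}w_jH'w_j^{-1}$. If $D_i$ is not normal in
  $\Gamma$ then, as $A$ is symmetric, there is an $a\in A$ with
  $D_i\not\le aD_ia^{-1}$. Hence $D_i\not\le(aw_j)H'(aw_j)^{-1}$ for
  some $j\le i$, and we take $w_{i+1}=aw_j$. By assumption the process
  ends with a normal subgroup $D_l$, where $l\le2n$.

  Conjugation by $w_i^{-1}$ maps $A^2\cap H$ into $A^{2i}\cap H$, so
  \eqref{large} gives
  $$
  [A^2\cap H:w_iH'w_i^{-1}]\le K^{4i+5}\le K^{13n}\;.
  $$
  Now apply parts (c) and (d) of Lemma~\ref{count}.
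\end{proof}

\section{Finding nilpotent subgroups}

We can now prove the local form of Theorem~\ref{main}. The set $A$ is
not required to lie in $H$.

\begin{prop}\label{nilpotent}
  Let $H$ be a subgroup which embeds in $\CD_n$. Then $H$ has a
  nilpotent subgroup $N$ with
  $$
  [A:N]\le K^{27n}\,[A:H]\;.
  $$
\end{prop}

\begin{proof}
  We identify $H$ with its image in $\CD_n$. Starting with $H_0=H$ and
  $\fh_0=\ft$, we construct decreasing sequences of subgroups $H_i$
  and closed subalgebras $\fh_i$ such that
  \begin{equation}\label{induction}
    \log H_i\subseteq\fh_i\;,\qquad[A:H_i]\le K^{9i}\,[A:H]\;,
  \end{equation}
  and the sets $U(\fh_i)$ increase strictly.

  Suppose that $H_i$ and $\fh_i$ are given. Let
  $0=\fz_0\subseteq\fz_1\subseteq\dots$ be the upper central series of
  $\fh_i$. Its terms are closed ideals, and their union is
  $\fh_i\cap U(\fh_i)$. As $A$ is finite, we can fix $j\ge1$ so large
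  that
  \begin{equation}\label{choice}
    \log(A^2\cap H_i)\cap U(\fh_i)\subseteq\fz_j\;.
  \end{equation}
  Let $\rho$ be the adjoint representation of $H_i$ on
  $\fh_i/\fz_{j-1}$. By Fact~\ref{log} its kernel is
  $$
  N=\{h\in H_i\mid\log h\in\fz_j\}\;.
  $$

  This group is nilpotent. Indeed, $N$ acts trivially on each factor
  $\fz_m/\fz_{m-1}$, so the $j$-th term of its lower central series
  acts trivially on $\fz_j$. Since $\fz_j$ contains $\log N$, that
  term is central in $N$.

  If $A^2\cap H_i\subseteq N$ then $[A:N]\le[A:H_i]$ by
  Lemma~\ref{count}(c), and we stop. Otherwise Lemma~\ref{deep} gives
  an element $g\in(A^2\cap H_i)\setminus N$ and a subgroup
  $H_{i+1}\le H_i$ with $[A^2\cap H_i:H_{i+1}]\le K^9$. Put
  $\xi=\log g$ and
  $$
  \fh_{i+1}=\big\{\eta\in\fh_i\;\big|\;[\eta,\xi]\in\fz_j\big\}\;.
  $$
  This is a closed subalgebra. If $h\in H_{i+1}$ then $\rho(h)$
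  commutes with $\rho(g)$, hence $[\log h,\xi]\in\fz_j$ by
  Fact~\ref{log}(c). Together with Lemma~\ref{count}(c) this proves
  \eqref{induction} for $i+1$.

  We have $\xi\notin\fz_j$, so $\xi\notin U(\fh_i)$ by \eqref{choice}.
  On the other hand $[\fh_{i+1},\xi]\subseteq\fz_j$, so $\xi$ is
  $\fh_{i+1}$-unipotent of order at most $j+1$. Thus
  $U(\fh_i)\subsetneq U(\fh_{i+1})$.

  By Proposition~\ref{hyperchain} the construction stops at some
  $i\le3n$. The subgroup $N$ obtained at that point is as required.
\end{proof}

\section{Finding normal subgroups}

\begin{prop}\label{abelian}
  Let $H_0$ be a normal subgroup of $\Gamma$ which embeds in $\CD_n$.
  Suppose that $\Gamma$ has no non-trivial abelian normal subgroup, or
  that all nilpotent subgroups of $\Gamma$ are virtually abelian. Then
  $\Gamma$ has an abelian normal subgroup $Z$ with
  $$
  [A:Z]\le K^{26n^2}\,[A:H_0]\;.
  $$
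\end{prop}

\begin{proof}
  In this proof a \emph{centraliser} means the centraliser in $H_0$ of
  a subset of $H_0$. By Fact~\ref{log}(a) and
  Proposition~\ref{centchain} with $E=0$, chains of centralisers have
  length at most $2n$.

  Let $H$ be a centraliser which is normal in $\Gamma$, beginning with
  $H=H_0$. Then $Z=Z(H)$ is an abelian normal subgroup of $\Gamma$. If
  $A^2\cap H\subseteq Z$ then $[A:Z]\le[A:H]$, and we stop.

  Otherwise we apply Lemma~\ref{deep} to the adjoint representation of
  $H$ on the closed span of $\log H$, whose kernel is $Z$. We obtain
  an element $g\in H\setminus Z$ such that the subgroup $H'$ of those
  elements of $H$ which commute with $g$ modulo $Z$ satisfies
  \eqref{large}.

  We claim that $H'=C_H(g)$. Under the first hypothesis this holds
  because $Z=1$. Assume the second, and let $h\in H'$. The group
  $\Span{g,h}$ is nilpotent, so $g^m$ and $h^m$ commute for some
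  $m\ge1$. By Fact~\ref{log}(a) so do $g$ and $h$.

  Thus $H'\ne H$, and the intersections of the conjugates of $H'$ are
  centralisers. We replace $H$ by the normal subgroup given by
  Lemma~\ref{core}, and repeat. The chains supplied by that lemma fit
  together into a single chain of centralisers. It has at most $2n$
  steps, and each of them contributes a factor $K^{13n}$.
\end{proof}

In general a centre appears in the course of this argument. We then
factor out its span over $F$, which can happen at most $n$ times.

\begin{prop}\label{soluble}
  Suppose that $\Gamma\le\CD_n$. Then $\Gamma$ has a soluble normal
  subgroup $S$ with $[A:S]\le K^{26n^3}$.
\end{prop}

\begin{proof}
  We consider pairs $(H,E)$, where $H$ is a normal subgroup of
  $\Gamma$ and $E$ is a $\Gamma$-stable $F$-subspace of $W$ closed
  under the bracket. Let $\fh$ denote the closed subalgebra generated
  by $\log H$, which is $\Gamma$-stable. We require that $\fh\cap E$
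  be soluble, and we begin with $(\Gamma,0)$.

  The subspace $\ft\cap E$ spans $E$. It is closed, being defined by
  linear equations with coefficients in $T$. So Fact~\ref{log}(b)
  shows that $[\fh,E]\subseteq E$. Set
  $$
  \fz=\big\{\zeta\in\fh\;\big|\;[\zeta,\fh]\subseteq E\big\}\;.
  $$

  Suppose first that $\fz\not\subseteq E$. The subspace $E'=E+F\fz$ is
  $\Gamma$-stable, and it is closed under the bracket by
  \eqref{leibniz}. Choose $\zeta_i\in\fz$ forming a basis of $E'$
  modulo $E$. Let $\xi\in\fh\cap E'$ and write
  $\xi\equiv\sum a_i\zeta_i$. For $\eta\in E\cup\fh$ we have
  $$
  [\eta,\xi]\equiv\sum\eta(a_i)\zeta_i\pmod E\;.
  $$
  If $\eta\in E\cup\fz$ then the left hand side lies in $E$, so $\eta$
  kills every $a_i$. Hence all of $E'$ kills the $a_i$, and the same
  formula gives $[\fh\cap E',\xi]\subseteq E$. It follows that
  $\fh\cap E'$ is soluble. In this case we replace $(H,E)$ by
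  $(H,E')$.

  Suppose next that $\fz\subseteq E$. The kernel of the adjoint
  representation of $H$ on $\fh/(\fh\cap E)$ is then
  $$
  S=\{h\in H\mid\log h\in E\}\;.
  $$
  It is normal in $\Gamma$, and soluble by Fact~\ref{log}(d). If
  $A^2\cap H\subseteq S$ then $[A:S]\le[A:H]$, and we stop. Otherwise
  Lemma~\ref{deep} and Fact~\ref{log}(c) give an element
  $g\in H\setminus S$ such that
  $$
  H'=\big\{h\in H\;\big|\;[\log h,\log g]\in E\big\}
  $$
  is a subgroup satisfying \eqref{large}. It is proper, since
  $\log g\notin\fz$. The intersections of its conjugates have the form
  $\{h\in H\mid\log h\in\fc_E(\Sigma)\}$. By
  Proposition~\ref{centchain} we may apply Lemma~\ref{core}, and we
  replace $H$ by the resulting normal subgroup.

  While $E$ stays fixed, every subgroup in the chains supplied by
  Lemma~\ref{core} is cut out from the first one by a condition
  $\log h\in\fc_E(\Sigma)$. So these chains have at most $2n$ steps in
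  total, and they contribute a factor of at most $K^{26n^2}$. The
  subspace $E$ only increases, and the process stops if $E=W$. Hence
  at most $n$ values of $E$ contribute.
\end{proof}

\section{Automorphism groups of varieties}

\begin{defn}
  A group is \emph{$n$-analytic} if it has a subgroup of finite index
  which embeds in $\CD_n$, for some field $\Bbbk$ as above.
\end{defn}

\begin{thm}\label{general}
  The conclusions of Theorems~\ref{main} and \ref{normal} hold for
  every $n$-analytic group $G$.
\end{thm}

\begin{proof}
  Let $G_0$ be a normal subgroup of finite index $m$ in $G$ which
  embeds in $\CD_n$. Put $H_0=\Gamma\cap G_0$, so that $[A:H_0]\le m$.
  Proposition~\ref{nilpotent} gives Theorem~\ref{main} with $C=m$, and
  Proposition~\ref{abelian} gives Theorem~\ref{normal}(b). In the
  situation of Theorem~\ref{normal}(a) the latter proposition says
  that $|A|\le mK^{26n^2}$, and we take $K=|A^3|/|A|$.

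  It remains to prove (c). By Schreier's lemma $B=A^{2m}\cap H_0$
  generates $H_0$, and $|B^3|\le K^{6m}|B|$ by Lemma~\ref{count}(a).
  Proposition~\ref{soluble} gives a soluble normal subgroup $S_0$ of
  $H_0$ with $[B:S_0]\le K^{156mn^3}$. The conjugates of $S_0$ in
  $\Gamma$ are finitely many soluble normal subgroups of $H_0$. Their
  product $S$ is therefore soluble and normal in $\Gamma$, and
  $[A:S]\le mK^{156mn^3}$ by Lemma~\ref{count}(c).
\end{proof}

We now check, by the method of \cite{BL} and \cite{CX}, that the
groups of the introduction are analytic. We use the following
consequence of Cassels' embedding theorem \cite{Ca}.

\begin{prop}[Cassels]\label{cassels}
  A finitely generated subring of $\BC$ embeds in $\BZ_p$ for
  infinitely many primes $p$.
\end{prop}

Let $\Bbbk$ be a finite unramified extension of $\BQ_p$, $p$ odd, with
residue field $\BF_q$. Let $\CX$ be a scheme of finite type over $O$
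whose generic fibre is a geometrically integral variety of dimension
$n$. Let $x\in\CX(\BF_q)$ be a point at which $\CX$ is smooth over
$O$, with local ring $\CO_x$ and maximal ideal $\fm_x$. We denote by
$G_x$ the group of those birational transformations of the generic
fibre which preserve $\CO_x$ and act trivially on $\CO_x/\fm_x^2$. It
acts faithfully on the completion of $\CO_x$, which is
$O[[x_1,\dots,x_n]]$. By Lemma~\ref{rescale},
\begin{equation}\label{local}
  G_x\text{ embeds in }\CD_n\;.
\end{equation}

\begin{prop}\label{analytic}
  Let $R\subseteq\BC$ be a finitely generated ring, and let $\CX$ be a
  scheme of finite type over $R$ such that $X=\CX\otimes_R\BC$ is an
  irreducible variety of dimension $n$. Then the image $G$ of
  $\Aut_R(\CX)$ in $\Aut(X)$ is $n$-analytic.
\end{prop}

\begin{proof}
  Enlarging $R$ can only enlarge $G$, so we may assume that the smooth
  locus of $\CX$ has an $R$-point. Embed $R$ in $\BZ_p$ with $p$ odd,
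  change the base to $\BZ_p$, and let $x$ be the reduction of this
  point. The group $G$ acts faithfully on the new generic fibre.

  The automorphisms of $\CX$ permute the finite set
  $\CX(\CO_x/\fm_x^2)$. Those which fix its tautological element
  induce elements of $G_x$. Hence $G\cap G_x$ has finite index in $G$,
  and we apply \eqref{local}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and \ref{normal}]
  The variety $X$, the generators of $G$ and their inverses involve
  only finitely many coefficients, so they are defined over a finitely
  generated subring of $\BC$. By Proposition~\ref{analytic} the group
  $G$ is $n$-analytic, and Theorem~\ref{general} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{out}]
  The group $\Out(F_r)$ is finitely generated. By a theorem of
  Horowitz \cite{Ho}, for $r\ge3$ it acts faithfully on the variety of
  $SL(2,\BC)$-characters of $F_r$, which is irreducible of dimension
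  $3r-3$. By a theorem of Bestvina, Feighn and Handel \cite{BFH}, all
  soluble subgroups of $\Out(F_r)$ are virtually abelian. So we may
  apply Theorem~\ref{normal}(b), and $26(3r-3)^2\le234r^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gromov}]
  Theorem~\ref{main} gives a nilpotent subgroup $N$ with
  $[S^L:N]\le L$. Hence $S^{i+1}N=S^iN$ for some $0\le i<L$. Then
  $\Span SN=S^iN$, so $\Span S\cap N$ has finite index in $\Span S$.
\end{proof}

\begin{rem}
  Let $\Lambda\le GL(d,\BC)$ be finitely generated. Then
  $\Aut(\Lambda)$ acts on $\Hom(\Lambda,GL(d))$, an affine scheme of
  finite type over $\BZ$. Let $X$ be an irreducible component of the
  complex fibre which contains the inclusion map. Its stabiliser has
  finite index, and acts faithfully on $X$ because the inclusion is
  injective. The stabiliser also acts on the closure of $X$ in the
  representation scheme over a suitable ring of algebraic integers. By
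  Proposition~\ref{analytic}, $\Aut(\Lambda)$ is $n$-analytic for some
  $n$.
\end{rem}

\begin{rem}
  Let $\Bbbk_0$ be any field of characteristic $0$. Taking
  $O=\Bbbk_0[[\pi]]$ in Lemma~\ref{rescale}, we see that the group of
  automorphisms of $\Bbbk_0[[x_1,\dots,x_n]]$ tangent to the identity
  embeds in $\CD_n$. For this group Theorems~\ref{main} and
  \ref{normal} hold with $C=1$ and $c=26n^3$.
\end{rem}

\section{Groups of birational transformations}

A group of birational maps need not have a subgroup of finite index
which is regular at a given point. However, a word of length $L$ is
regular at most points over a field of size roughly $L$.

\begin{proof}[Proof of Theorem~\ref{birational}]
  We may assume that $X$ is smooth and affine. Over a suitable
  finitely generated ring $R$ it has a smooth affine model $\CX$ with
  geometrically irreducible fibres. We may also assume that $\CX$ has
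  an open subscheme $\CU$, meeting every fibre, on which each element
  of $S$ is an open immersion into $\CX$. We embed $R$ in $\BZ_p$ for
  an odd prime $p$. Below, $q$ is a power of $p$, and the constants
  $C_i$ depend only on these choices.

  By the Lang--Weil estimates \cite{LW}, for all large $q$ we have
  $$
  \tfrac12q^n\le|\CX(\BF_q)|\le2q^n\;,\qquad
  |\CX(\BF_q)\setminus\CU(\BF_q)|\le C_1q^{n-1}\;.
  $$
  Fix such a $q$ with $4C_1L\le q\le C_2L$, and change the base to the
  corresponding unramified extension $O$ of $\BZ_p$.

  For each $a\in A$ fix an expression $a=s_L\cdots s_1$ with
  $s_i\in S$. Call $x\in\CX(\BF_q)$ \emph{good} for $a$ if the points
  $x,\ s_1(x),\ \dots,\ s_{L-1}\cdots s_1(x)$ successively lie in
  $\CU$. Then $a$ is an open immersion near $x$. Since the $s_i$ are
  injective on $\CU(\BF_q)$, at most $C_1q^{n-1}$ points are lost at
  each of the $L$ steps. So at least half of all points are good for
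  $a$. It follows that some point $x$ is good for at least half of the
  elements of $A$.

  Each of these elements maps the tautological point of
  $\CX(\CO_x/\fm_x^2)$ to another point of this set. As $\CX$ is
  smooth and $\fm_x/\fm_x^2$ has dimension $n+1$, the set has
  $|\CX(\BF_q)|\,q^{n(n+1)}\le2q^{n(n+2)}$ elements. If $a$ and $b$
  give the same point then $a^{-1}b\in G_x$. With $H=\Span S\cap G_x$
  we therefore have
  $$
  |A^2\cap H|\ge\frac{|A|}{4q^{n(n+2)}}\;.
  $$
  Lemma~\ref{count}(b) gives $[A:H]\le C_3KL^{n(n+2)}$. The theorem
  now follows from \eqref{local} and Proposition~\ref{nilpotent}.
\end{proof}

\section{Examples}

\begin{ex}
  Let $G=\Aut\big(\BZ[x_1,\dots,x_n]\big)$. In the proof of
  Proposition~\ref{analytic} we may take $p=3$ and $x$ the origin. The
  ring $\CO_x/\fm_x^2$ has $3^{n+2}$ elements, so $G\cap G_x$ has
  index at most $3^{n(n+2)}$. By Proposition~\ref{nilpotent}, every
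  symmetric subset of $G$ of tripling at most $K$ is covered by
  $$
  3^{n(n+2)}K^{27n}
  $$
  cosets of a nilpotent subgroup. Some constant factor depending on
  $n$ is needed, since $A$ could be the group of permutations of the
  variables.
\end{ex}

\begin{ex}\label{class}
  The class of the nilpotent subgroup in the previous example cannot
  be bounded, even for $n=2$. Consider the maps
  $$
  a(x,y)=(x+1,y)\;,\qquad b(x,y)=(x,y+x^d)\;.
  $$
  They generate a nilpotent group, so the tripling of
  $A=\{1,a^{\pm1},b^{\pm1}\}^L$ is bounded in terms of $d$ alone.
  Suppose that $A$ is covered by at most $L$ cosets of a subgroup $N$,
  as happens for the subgroup of the previous example when $L$ is
  large. Then $N$ contains $a^i$ and $b^j$ for some positive $i$ and
  $j$. Forming repeated commutators of $b^j$ with $a^i$ amounts to
  taking successive differences of the polynomial $jx^d$. Hence the
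  class of $N$ is at least $d+1$.
\end{ex}

\end{document}
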